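\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=25mm,bottom=30mm,left=23mm,right=23mm]{geometry}

\newtheorem{Lem}{\bf Lemma}[section]
\newtheorem{Pro}[Lem]{\bf Proposition}
\newtheorem{ThmA}{\bf Theorem}
\renewcommand{\theThmA}{\Alph{ThmA}}
\newtheorem{CorA}[ThmA]{\bf Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tM}{\widetilde{\mathcal{M}}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}

\title{\bf Crossed product decompositions and W$^*$-superrigidity for type III Bernoulli actions of all non-amenable ICC groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
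\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be any non-amenable ICC group and let $\Gamma\curvearrowright B$ be the Bernoulli action whose base is the amenable type III$_1$ factor with a weakly mixing state. We show that every decomposition $B\rtimes\Gamma=A\rtimes\Lambda$, for an arbitrary outer action on an arbitrary factor $A$, comes from a quotient of $\Gamma$, up to an amenable normal subgroup of $\Lambda$. As a consequence, this Bernoulli action is W$^*$-superrigid in the sense of Isono for every nontrivial group with trivial amenable radical. Isono's theorem needed $A$ to be amenable and $\Gamma$ to satisfy a unique crossed product decomposition property for all of its trace preserving actions. Our proof uses neither property (T) nor any approximation property of the group.
\end{abstract}

\section{Introduction}

An action $\Gamma\curvearrowright B$ is called W$^*$-superrigid if the algebra $B\rtimes\Gamma$ determines the group and the action. For actions on probability spaces, the first examples were found by Popa and Vaes \cite{PV09}, and Ioana \cite{Io10} proved that Bernoulli actions of ICC property (T) groups are W$^*$-superrigid. Theorems of this kind usually draw their strength from a geometric or analytic hypothesis on $\Gamma$.

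Isono \cite{Is19} proved the first such theorem for actions on amenable factors. It concerns the following objects, which we fix for the whole article. Let $B_0$ be the amenable type III$_1$ factor with separable predual. Let $\varphi_0$ be a faithful normal state on $B_0$ which is \textit{weakly mixing}, meaning that its centralizer is $\C1$. For a countable group $\Gamma$, put
$$(B,\varphi)=\bigotimes_\Gamma(B_0,\varphi_0),\qquad M=B\rtimes_\alpha\Gamma,$$
where $\alpha$ is the Bernoulli shift. The canonical unitaries of $M$ are denoted by $u_g$.

Theorems C and D of \cite{Is19} describe the decompositions $M=A\rtimes\Lambda$ under two hypotheses. The first is that the factor $A$ is amenable. The second is that $\Gamma$ is an ICC group in the class $\mathcal C$ of Vaes and Verraedt \cite{VV14}. Membership in $\mathcal C$ is itself a unique decomposition theorem, required of \textit{all} trace preserving cocycle actions of $\Gamma$. It is supplied by \cite{PV11,PV12,Io12} for groups such as non-elementary hyperbolic groups and free products. To our knowledge it is open for $\mathrm{PSL}_n(\Z)$, $n\geq3$. The earlier classification results \cite{VV14,Ve15} also work with the class $\mathcal C$, and compare $M$ with other Bernoulli crossed products.

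Our main theorem removes both hypotheses. It is stated for cocycle actions, so that it applies to every irreducible regular subfactor $A\subset M$ with expectation.

\begin{ThmA}\label{thmA}
Let $\Gamma$ be any non-amenable ICC countable group. Suppose that $M=A\rtimes\Lambda$ for an outer cocycle action of a discrete group $\Lambda$ on a factor $A$, with canonical unitaries $v_s$. Then there exist
\begin{itemize}
\item a normal subgroup $\Gamma_0\leq\Gamma$ and an amenable normal subgroup $\Lambda_0\leq\Lambda$;
\item a surjective homomorphism $\pi\colon\Gamma\to\Lambda/\Lambda_0$ with kernel $\Gamma_0$;
\item a unitary $u\in M$;
\end{itemize}
such that
$$u(B\rtimes\Gamma_0)u^*=A\rtimes\Lambda_0\qquad\text{and}\qquad uu_gu^*\in(A\rtimes\Lambda_0)v_s\quad\text{for all }g\in\Gamma,\ s\in\pi(g).$$
\end{ThmA}

Both subgroups are needed. Every normal subgroup $\Gamma_0$ gives a cocycle crossed product decomposition $M=(B\rtimes\Gamma_0)\rtimes\Gamma/\Gamma_0$. Next, suppose that $(B_0,\varphi_0)$ is a tensor square, and let $A_0\subset B_0$ be the fixed point algebra of the flip. Then $B_0=A_0\rtimes\Z/2\Z$, and $M$ is a crossed product of $\bigotimes_\Gamma A_0$ by $\Z/2\Z\wr\Gamma$. The theorem gives no information when $\Lambda$ is amenable.

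Recall that the \textit{amenable radical} of a group is its largest amenable normal subgroup. A nontrivial group with trivial amenable radical is automatically non-amenable and ICC.

\begin{CorA}\label{corB}
Keep the setting of Theorem \ref{thmA}.
\begin{itemize}
\item[$\rm(1)$] If $\Lambda$ has trivial amenable radical, then $A$ is unitarily conjugate to $B\rtimes\Gamma_0$ for a normal subgroup $\Gamma_0\leq\Gamma$, and $\Lambda\simeq\Gamma/\Gamma_0$.
\item[$\rm(2)$] Suppose that $A$ is amenable and $\Gamma$ has trivial amenable radical, or that $\Gamma$ is simple and $\Lambda$ is non-amenable. Then $\Gamma_0$ is trivial, so $B$ is unitarily conjugate to $A\rtimes\Lambda_0$.
\end{itemize}
If the hypotheses of both items hold, then $\Lambda\curvearrowright A$ is cocycle conjugate to $\alpha$.
\end{CorA}

For example, let $\Gamma$ be any non-amenable simple group. Then $M$ has exactly one decomposition as a crossed product of a factor by an outer action of a nontrivial group with trivial amenable radical, up to cocycle conjugacy. The amenability of the base factor is now part of the conclusion.

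\subsection*{Application: W$^*$-superrigidity}

When the second action preserves a state, cocycle conjugacy improves to conjugacy. The next theorem has the conclusion of \cite[Theorem C]{Is19}. It applies to all $\mathrm{PSL}_n(\Z)$, $n\geq2$, to all non-amenable simple groups, and to direct products of such groups.

\begin{ThmA}\label{thmC}
Let $\Gamma$ be a nontrivial countable group with trivial amenable radical. Let $\Lambda\curvearrowright^\beta(A,\psi)$ be an outer action on a factor, preserving a faithful normal state, such that $A\rtimes\Lambda\simeq M$. Assume that $A$ is amenable, or that $\Gamma$ is simple and $\Lambda$ is non-amenable. Then there exist
\begin{itemize}
\item a surjective homomorphism $\varpi\colon\Lambda\to\Gamma$ with finite kernel $\Lambda_0$;
\item a unitary representation $\rho$ of $\Lambda$ on a Hilbert space $H$, and an $\Ad\rho$-invariant faithful normal state $\omega$ on $\B(H)$;
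\item a state preserving isomorphism $(A\rtimes\Lambda_0,\psi\circ E_A)\simeq(B\ovt\B(H),\varphi\otimes\omega)$;
\end{itemize}
such that the isomorphism carries $\Ad(v_s)$ to $\alpha_{\varpi(s)}\otimes\Ad\rho(s)$ for all $s\in\Lambda$. In particular, if $\beta$ is weakly mixing and $\Lambda$ has no nontrivial finite normal subgroup, then $\beta$ is conjugate to $\alpha$.
\end{ThmA}

\subsection*{Application: actions which are not outer}

A large part of the proof needs no assumption at all on $\Lambda\curvearrowright A$. This gives the following result.

\begin{ThmA}\label{thmD}
Let $\Gamma$ be a non-amenable ICC countable group. If $M=A\rtimes\Lambda$ for any cocycle action of a discrete group on any von Neumann algebra $A$, then the center of $A$ is atomic. In particular $M$ is not of the form $L^\infty(X)\rtimes\Lambda$ for any nonsingular action, free or not.
\end{ThmA}

\subsection*{Idea of the proof of Theorem \ref{thmA}}

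We use the comultiplication $\delta\colon M\to M\ovt L\Lambda$ of the unknown decomposition, as in \cite{PV09,Io10}. There are three steps.

First, we show that $\delta$ commutes with the modular flow of $\varphi$ after a unitary conjugation. Popa's malleability and spectral gap arguments \cite{Po05,Po06} prove this up to an amplification and a perturbation by a positive operator $h$. Comparing states through Connes cocycles in this way is an idea of \cite{HSV16,Is19}; see also \cite{Ve15,Ma16}. We then use the coassociativity of $\delta$ to show that the spectral measure of $h$ is idempotent under convolution. This forces $h$ to be a projection.

Second, we consider the algebra $\cE$ of modular invariant elements in $B'\cap\langle M,A\rangle$. The translates of a finitely supported element of $B$ are almost orthogonal. By Bessel's inequality and the first step, $\cE$ commutes with a nonzero trace class operator. It follows that $\cE$ is a direct sum of matrix algebras. This step replaces the class $\mathcal C$.

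Third, $\Gamma$ and $\Lambda$ act on the atoms of the center of $\cE$. The two actions commute and are transitive, so their stabilizers $\Gamma_0$ and $\Lambda_0$ are normal and have isomorphic quotients. The amenability of $B$ makes $\Lambda_0$ amenable, and an atom turns out to be a Jones projection for $A\rtimes\Lambda_0$.

The weak mixing of the modular flow is essential in the first two steps. We make no claim about almost periodic states or about type II$_1$ factors.

\section{Preliminaries}

\subsection*{Connes cocycles}

We refer to \cite{Ta03} for modular theory. For a von Neumann algebra $P$, we view the standard form $L^2(P)$ as a $P$-bimodule, and write $\psi^{1/2}$ for the positive vector representing $\psi\in P_*^+$. An automorphism $\gamma$ acts on $L^2(P)$ by its canonical implementation, and on functionals by $\gamma\psi=\psi\circ\gamma^{-1}$.

Fix a faithful normal state $\varphi$ on $P$ with modular flow $\sigma$. For faithful normal states $\psi,\psi'$ with cocycles $c_t=[D\psi:D\varphi]_t$ and $c'_t=[D\psi':D\varphi]_t$, put
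$$\Int(\psi,\psi')=\{x\in P\mid c_t\sigma_t(x)=xc'_t\ \text{ for all }t\in\R\}.$$
Then $\Int(\psi,\psi)$ is the centralizer $P_\psi$. Moreover $\Int(\psi,\psi')^*=\Int(\psi',\psi)$ and $\Int(\psi,\psi')\Int(\psi',\psi'')\subset\Int(\psi,\psi'')$. The one-parameter unitary group
$$\Delta^{it}_{\psi,\psi'}\,\xi=c_t(\Delta_\varphi^{it}\xi)(c'_t)^*,\qquad\xi\in L^2(P),$$
fixes $x\psi'^{1/2}$ for all $x\in\Int(\psi,\psi')$. Conversely, the polar part of a fixed vector lies in $\Int(\psi,\psi')$, by the uniqueness of the polar decomposition.

We write $P^\infty=P\ovt\B(\ell^2)$, with the weight $\varphi\otimes\Tr$, and still denote its modular flow by $\sigma$. A \textit{row} over $P$ is an element of $P\ovt\B(\ell^2,\C)$. Let $k$ be a positive self-adjoint operator affiliated with $(P_\varphi)^\infty$. We denote its support by $s(k)$, let $k^{it}$ vanish on its kernel, and put $\varphi_k=(\varphi\otimes\Tr)(k\,\cdot\,)$. A weight is determined by its Connes cocycle. Hence, for a row $w$,
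\begin{equation}\label{eq:row}
w^*w=s(k),\quad c_t\sigma_t(w)=wk^{it}\ \ (t\in\R)\qquad\Longrightarrow\qquad ww^*\in P_\psi,\quad\psi(w\,\cdot\,w^*)=\varphi_k .
\end{equation}

\subsection*{Bernoulli actions}

For any infinite tensor product $C=\bigotimes_\Gamma(C_0,\omega_0)$ we have $L^2(C)=\bigoplus_SH_S$. Here $S$ runs over the finite subsets of $\Gamma$, and $H_S=\bigotimes_S(L^2(C_0)\ominus\C)$. Let $U$ be the Koopman representation of the shift and put $\mathcal K_C=L^2(C)\ominus\C$. The formula
\begin{equation}\label{eq:reg}
\mathcal K_C\to\ell^2(\Gamma)\otimes\mathcal K_C,\qquad H_S\ni\xi\mapsto|S|^{-1/2}\sum_{g\in S}1_{\{g\}}\otimes U_g^*\xi,
\end{equation}
defines an isometry. It carries $U_g$ to the left regular representation on the first leg, and the modular flow to the modular flow on the second leg.

The modular flow of $\varphi_0$ has no non-scalar eigenoperator. Indeed an eigenoperator is a multiple of a unitary, since the centralizer is trivial, and the KMS condition then shows that it is fixed. So $\Delta^{it}_\varphi$ has no eigenvector in $\mathcal K_B$. Therefore $B_\varphi=\C1$ and $M_\varphi=L\Gamma$, where $\varphi$ also denotes the canonical state of $M$. A state preserving inner automorphism of $B$ is trivial, so $\alpha$ is outer and $B'\cap M=\C1$.

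Let $(N,\tau)$ be a tracial von Neumann algebra with separable predual. For a subgroup $\Sigma\leq\Gamma$ put
$$\cM_\Sigma=(B\rtimes\Sigma)\ovt N,\qquad Q_\Sigma=L\Sigma\ovt N,\qquad\cM=\cM_\Gamma,\qquad Q=Q_\Gamma .$$
All canonical product states will be denoted by $\varphi$, and their modular flows by $\sigma$. Thus $Q=\cM_\varphi$. We write $\Tr$ for the canonical trace of $Q^\infty$.

\begin{Lem}\label{wm}
Let $k,k'$ be positive self-adjoint operators affiliated with $Q^\infty$, and assume that $\Tr(k')<\infty$ or $\Tr(s(k'))<\infty$. Let $x\in s(k)\cM^\infty s(k')$ satisfy $\sigma_t(x)=k^{-it}xk'^{it}$ for all $t$. Then $x\in Q^\infty$, and hence $k^{it}x=xk'^{it}$.
\end{Lem}
\begin{proof}
The element $y=x-E_{Q^\infty}(x)$ satisfies the same relation. Let $q\leq s(k')$ be a spectral projection of $k'$ of finite trace. The vector $y\varphi_q^{1/2}$ lies in
$$L^2(\cM^\infty)\ominus L^2(Q^\infty)=\mathcal K_B\otimes L^2(Q^\infty),$$
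and it is fixed by $\xi\mapsto k^{it}(\Delta_\varphi^{it}\xi)k'^{-it}$. By \eqref{eq:reg}, this space embeds into $\mathcal K_B\otimes\mathcal L$, where $\mathcal L=\ell^2(\Gamma)\otimes L^2(Q^\infty)$. Under this embedding both actions of $Q^\infty$ are on $\mathcal L$, while $\Delta_\varphi^{it}$ acts on $\mathcal K_B$. The tensor product of a representation of $\R$ without eigenvectors with any unitary representation has no nonzero fixed vector. So $yq=0$. Such projections $q$ increase to $s(k')$, hence $y=0$.
\end{proof}

We next define a deformation of $\cM$, which is a variant of the malleable deformations of \cite{Po05}. Put
$$C=\bigotimes_\Gamma\big(B_0\ovt L^\infty[0,1]\big),\qquad\tM=\big((B\ovt C)\rtimes\Gamma\big)\ovt N .$$
Each $g\in\Gamma$ now carries two copies of $B_0$ and a uniformly distributed label in $[0,1]$. For an interval $I\subset[0,1]$, let $\gamma_I$ exchange the two copies of $B_0$ at those $g$ whose label lies in $I$. This is an involutive automorphism of $\tM$ which preserves $\varphi$ and fixes $Q$. For adjacent intervals we have $\gamma_I\gamma_{I'}=\gamma_{I\cup I'}$.

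Let $e_\cM$ be the projection of $L^2(\tM)$ onto $L^2(\cM)$. On $H_S\otimes L^2(Q)\subset L^2(\cM)$, the operator $e_\cM\gamma_Ie_\cM$ is the scalar $(1-|I|)^{|S|}$. So it is a positive contraction, and for all $\xi\in L^2(\cM)$ we get
\begin{equation}\label{eq:trans}
\langle\gamma_I\xi,\xi\rangle\geq\|e_\cM\gamma_I\xi\|^2\qquad\text{and}\qquad\lim_{|I|\to0}\|\gamma_I\xi-\xi\|=0 .
\end{equation}

Let $\mathcal H_N$ be the $\cM$-bimodule $L^2(M)\otimes L^2(M)\otimes L^2(N)$. The left action is on the first and third legs, and the right action is on the second and third legs.

\begin{Lem}\label{coarse}
The $\cM$-bimodule $L^2(\tM)\ominus L^2(\cM)$ is weakly contained in $\mathcal H_N$.
\end{Lem}
\begin{proof}
This bimodule is $\mathcal K_C\otimes L^2(\cM)$. The unitaries $u_g$ act diagonally on the left, while $B\ovt N$ on the left and $\cM$ on the right act on the second leg. By \eqref{eq:reg}, it is contained in a multiple of
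$$\ell^2(\Gamma)\otimes L^2(\cM)\simeq L^2(\cM)\otimes_{B\ovt N}L^2(\cM).$$
Since $B$ is semidiscrete, the $B\ovt N$-bimodule $L^2(B\ovt N)$ is weakly contained in $L^2(B)\otimes L^2(B)\otimes L^2(N)$. Weak containment is preserved by relative tensor products \cite{AD95}, and the lemma follows.
\end{proof}

\subsection*{Crossed products and basic constructions}

Suppose that $M=A\rtimes\Lambda$ for a cocycle action on a von Neumann algebra $A$. Then $\Lambda$ is countable. Put $N=L\Lambda$, with canonical unitaries $\lambda_s$ and comultiplication $\delta_N(\lambda_s)=\lambda_s\otimes\lambda_s$. Let $p_s$ be the projection of $L^2(M)$ onto $L^2(A)v_s$, and put
$$W=\sum_{s\in\Lambda}p_s\otimes\lambda_s\in\B(L^2(M))\ovt N .$$
The map $\delta(x)=W(x\otimes1)W^*$ is an embedding $M\to M\ovt N$. It satisfies $\delta(av_s)=av_s\otimes\lambda_s$ for $a\in A$, and $(\delta\otimes\id)\delta=(\id\otimes\delta_N)\delta$.

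The basic construction $M_1=\langle M,A\rangle=(JAJ)'$ is generated by $M$ and the $p_s$. The formula $\widehat\beta_s=\Ad(Jv_sJ)$ defines an action of $\Lambda$ on $M_1$. Its fixed point algebra is $M$, and $\widehat\beta_s(p_r)=p_{rs^{-1}}$. Denote by $f_s$ the minimal projections of $\ell^\infty(\Lambda)\subset\B(\ell^2(\Lambda))$, and put
\begin{equation}\label{eq:kappa}
\kappa(y)=W\Big(\sum_{s\in\Lambda}\widehat\beta_s(y)\otimes f_s\Big)W^*,\qquad y\in M_1 .
\end{equation}
Then $\kappa|_M=\delta$ and $\kappa(p_s)=1\otimes f_s$. So $\kappa$ embeds $M_1$ into $M\ovt\B(\ell^2(\Lambda))$.

Fix a faithful normal state $\chi$ on $M$ with $\chi=\chi\circ E_A$, and put
$$d_t=[D\varphi:D\chi]_t,\qquad c_t=\delta(d_t)(d_t^*\otimes1),\qquad\widehat\sigma_t=\Ad(d_t\Delta_\chi^{it})|_{M_1} .$$
The flow $\sigma^\chi$ preserves each $Av_s$, so $\Delta_\chi^{it}$ commutes with all $p_s$. Checking on generators, we see that $\Ad(\Delta_\chi^{it})$ preserves $M_1$, commutes with $\widehat\beta$, and is carried by $\kappa$ to $\sigma_t^\chi\otimes\id$. Hence $\widehat\sigma$ is a flow on $M_1$ which extends $\sigma$ and commutes with $\widehat\beta$, and
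\begin{equation}\label{eq:equiv}
\kappa\circ\widehat\sigma_t=\Ad(c_t)\circ(\sigma_t\otimes\id)\circ\kappa .
\end{equation}

The algebra $\delta(M)$ is globally invariant under the modular flow of $\chi\otimes\tau$. Let $E_\delta$ be the corresponding conditional expectation, and define a state on $\cM=M\ovt N$ by $\psi_\delta=\varphi\circ\delta^{-1}\circ E_\delta$. Since $(\chi\otimes\tau)\circ\delta=\chi$, we have $[D\psi_\delta:D(\chi\otimes\tau)]_t=\delta(d_t)$. For $s\neq e$, the element $1\otimes\lambda_s$ is orthogonal to $\delta(M)$ with respect to $\chi\otimes\tau$. Therefore
\begin{equation}\label{eq:psi}
[D\psi_\delta:D\varphi]_t=c_t,\qquad\delta(L\Gamma)\subset\cM_{\psi_\delta},\qquad\psi_\delta|_{1\otimes N}=\tau .
\end{equation}
Finally, coassociativity gives
\begin{equation}\label{eq:coass}
(\delta\otimes\id)(c_t)\,(c_t\otimes1)=(\id\otimes\delta_N)(c_t).
\end{equation}

\section{Rigidity of states with a large centralizer}

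In this section $(N,\tau)$ is arbitrary. The following proposition is a relative of \cite[Theorem 3.1]{HSV16} and \cite[Theorem 5.2]{Is19}. We give a direct proof which does not pass through the continuous core.

\begin{Pro}\label{states}
Let $\psi$ be a faithful normal state on $\cM$, and let $\Sigma\leq\Gamma$ be a subgroup such that $c_t:=[D\psi:D\varphi]_t\in\cM_\Sigma$ for all $t$. Suppose that there is a subgroup $G\leq\mathcal U(\cM_\psi)$ whose representation $\xi\mapsto v\xi v^*$ on $\mathcal H_N$ has no almost invariant vectors. Then there are a row $\Omega$ over $\cM_\Sigma$ and a positive self-adjoint operator $h$ affiliated with $Q_\Sigma^\infty$ such that
$$\Omega\Omega^*=1,\qquad\Omega^*\Omega=s(h),\qquad c_t\sigma_t(\Omega)=\Omega h^{it}\quad(t\in\R).$$
In particular $\psi(\Omega\,\cdot\,\Omega^*)=\varphi_h$ and $\Tr(h)=1$.
\end{Pro}
\begin{proof}
Extend $\psi$ to $\tM$ by the canonical conditional expectation onto $\cM$. This does not change $c_t$. By Lemma \ref{coarse}, there are a finite set $F\subset G$ and $K>0$ such that
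\begin{equation}\label{eq:gap}
\|\xi-e_\cM\xi\|\leq K\max_{v\in F}\|v\xi v^*-\xi\|\qquad\text{for all }\xi\in L^2(\tM).
\end{equation}
For an interval $I$, let $z_I\in\tM$ be the join of the right supports of the elements of $\Int(\gamma_I\psi,\psi)$.

\medskip
\noindent\textbf{Step 1.} \textit{We have $\psi(z_I)\to1$ as $|I|\to0$.}

Write $\gamma=\gamma_I$ and put
$$\xi_t=c_t\Delta_\varphi^{it}\psi^{1/2}=\psi^{1/2}c_t,\qquad\eta_t=\Delta_{\gamma\psi,\psi}^{it}(\gamma\psi)^{1/2}=\gamma(\xi_t)c_t^*=\eta_0\,\gamma(c_t)c_t^* .$$
For $v\in G$, the unitary $\Delta^{it}_{\gamma\psi,\psi}$ commutes with $\xi\mapsto\gamma(v)\xi v^*$. Also $\eta_t$ is obtained from $\eta_0$ by right multiplication with a unitary. Hence
$$\|v\eta_tv^*-\eta_t\|\leq\|(v-\gamma(v))\eta_0\|+\|\gamma(v)\eta_0v^*-\eta_0\| .$$
The right hand side does not depend on $t$. It tends to $0$ as $|I|\to0$, because $\eta_0\to\psi^{1/2}$ and $\gamma(v)\eta_0\to v\psi^{1/2}=\psi^{1/2}v$ by \eqref{eq:trans}.

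Let $0<\varepsilon<1$. For small $|I|$, \eqref{eq:gap} gives $\|e_\cM\eta_t\|^2\geq1-\varepsilon$ for all $t$. Since $e_\cM$ is right $\cM$-modular, \eqref{eq:trans} yields
$$\langle\eta_t,\psi^{1/2}\rangle=\langle\gamma\xi_t,\xi_t\rangle\geq\|e_\cM\gamma\xi_t\|^2=\|e_\cM\eta_t\|^2\geq1-\varepsilon .$$
By the mean ergodic theorem, there is a vector $\eta$ fixed by $\Delta^{it}_{\gamma\psi,\psi}$ with $\|\eta\|\leq1$ and $\langle\eta,\psi^{1/2}\rangle\geq1-\varepsilon$. Its polar part lies in $\Int(\gamma\psi,\psi)$, so $\eta=\eta z_I$. Thus $\psi(z_I)^{1/2}=\|\psi^{1/2}z_I\|\geq1-\varepsilon$.

\medskip
\noindent\textbf{Step 2.} \textit{We have $z_{[0,1]}=1$.}

The space $\Int(\gamma_I\psi,\psi)$ is a right $\tM_\psi$-module, so $z_I$ is a central projection of $\tM_\psi$. In particular $z_I\psi^{1/2}$ commutes with $G$, and \eqref{eq:gap} shows that $z_I\in\cM$. A measure preserving transformation of the labels gives a $\varphi$-preserving automorphism of $\tM$ which fixes $\cM$ pointwise. Hence $z_I$ depends only on $|I|$. The map $x\mapsto\gamma_I(x^*)$ preserves $\Int(\gamma_I\psi,\psi)$. So the join of the left supports of the elements of this space is $\gamma_I(z_I)$.

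Fix $n\geq1$ and let $z$ be the common value of $z_I$ for $|I|=1/n$. Put $\gamma_j=\gamma_{[0,j/n]}$. Applying $\gamma_{j-1}$ to the preceding statements, we see that the right supports of the elements of $\Int(\gamma_j\psi,\gamma_{j-1}\psi)$ have join $\gamma_{j-1}(z)$, and that their left supports have join $\gamma_j(z)$.

Let $\xi$ be a vector with $z\xi\neq0$. We can then choose successively $x_j\in\Int(\gamma_j\psi,\gamma_{j-1}\psi)$ such that $x_j\cdots x_1\xi\neq0$. As $x_n\cdots x_1\in\Int(\gamma_n\psi,\psi)$, we conclude that $z\leq z_{[0,1]}$. Now let $n\to\infty$ and use Step 1.

\medskip
\noindent\textbf{Step 3.} \textit{Construction of $\Omega$ and $h$.}

Let $p\in\cM_\Sigma\cap\cM_\psi$ be a nonzero projection and write $\gamma=\gamma_{[0,1]}$. By Step 2 there is $x\in\Int(\psi,\gamma\psi)$ with $px\neq0$. The nonzero vector $\zeta=px(\gamma\psi)^{1/2}$ is fixed by $\Delta^{it}_{\psi,\gamma\psi}$.

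Put $\mathcal R=(C\rtimes\Gamma)\ovt N$, which contains $\gamma(\cM)$. We have
$$L^2(\cM_\Sigma)=L^2(B)\otimes L^2(Q_\Sigma)\qquad\text{and}\qquad L^2(\tM)=L^2(B)\otimes L^2(\mathcal R).$$
On both spaces, $\cM_\Sigma$ acts on the left through the same inclusion into the semifinite algebra $\mathcal B=\B(L^2(B))\ovt Q_\Sigma$. Let $\Delta_B$ and $\Delta_{\mathcal R}$ be the modular operators of $\varphi$ on $B$ and $\mathcal R$. Then $V_t=c_t(\Delta_B^{it}\otimes1)$ is a one-parameter unitary group in $\mathcal B$. On $L^2(\tM)$ we have $\Delta_{\psi,\gamma\psi}^{it}=V_tV'_t$, where
$$V_t'\xi=\big((1\otimes\Delta_{\mathcal R}^{it})\xi\big)\gamma(c_t)^* .$$
The unitary $V'_t$ commutes with $\mathcal B$. So the normal functional $\langle\,\cdot\,\zeta,\zeta\rangle$ on $\mathcal B$ is $\Ad(V_t)$-invariant, and it is supported by $p$. A suitable spectral projection $f$ of its density is nonzero, has finite trace, commutes with all $V_t$, and satisfies $f\leq p$.

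Fix an orthonormal basis $(b_j)_j$ of $L^2(B)$ and use it to identify $\mathcal B$ with $Q_\Sigma^\infty$. Write $fV_t=k^{it}$, where $k$ is affiliated with $Q^\infty_\Sigma$ and $s(k)=f$. The vectors $\zeta_j=f(b_j\otimes1)\in pL^2(\cM_\Sigma)$ satisfy
$$\sum_j\|\zeta_j\|^2=\Tr(f)\qquad\text{and}\qquad c_t\Delta_\varphi^{it}\zeta_j=\sum_l\zeta_l\,(k^{it})_{lj}.$$
So the row $(\zeta_j)_j$ is a nonzero vector of $L^2(\cM^\infty_\Sigma)$. Its polar part $w$ is a nonzero row over $\cM_\Sigma$ with
$$ww^*\leq p,\qquad w^*w\leq f,\qquad c_t\sigma_t(w)=wk^{it}.$$
By Lemma \ref{wm}, $w^*w$ lies in $Q^\infty\cap\cM_\Sigma^\infty=Q_\Sigma^\infty$ and commutes with $k$. Replacing $k$ by $kw^*w$, we may assume that $s(k)=w^*w$. Note that $ww^*\in\cM_\Sigma\cap\cM_\psi$.

By maximality there is a countable family of such pairs $(w_n,k_n)$ with $\sum_nw_nw_n^*=1$. Let $\Omega$ be the concatenation of the rows $w_n$, and put $h=\bigoplus_nk_n$. The last assertion follows from \eqref{eq:row}.
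\end{proof}

\section{The comultiplication and the relative commutant of $B$}

Throughout this section $\Gamma$ is non-amenable and ICC, and $M=A\rtimes\Lambda$ for an arbitrary cocycle action on a von Neumann algebra. We use the notation $N=L\Lambda$, $\delta$, $\kappa$, $c_t$, $\widehat\sigma$ and $\widehat\beta$ of Section 2.

\subsection*{Untwisting the modular flow}

\begin{Pro}\label{untwist}
There is a unitary $\Omega\in M\ovt N$ such that $c_t=\Omega\sigma_t(\Omega^*)$ for all $t\in\R$.
\end{Pro}
\begin{proof}
We first check that Proposition \ref{states} applies to $\psi_\delta$, with $\Sigma=\Gamma$ and $G=\{\delta(u_g)\mid g\in\Gamma\}$. Consider the unitary on $\mathcal H_N$ given by
$$\xi\otimes\eta\otimes\lambda_l\mapsto\xi\otimes\eta\otimes\lambda_{slr},\qquad\xi\in p_sL^2(M),\ \eta\in p_rL^2(M).$$
It identifies a multiple of the coarse $M$-bimodule with $\mathcal H_N$, viewed as an $M$-bimodule through $\delta$. By Fell absorption, the conjugation representation of $G$ on $\mathcal H_N$ is a multiple of the regular representation of $\Gamma$. It has no almost invariant vectors, because $\Gamma$ is non-amenable.

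So we obtain $\Omega$ and $h$ as in Proposition \ref{states}. Define $\theta\colon M\to s(h)\cM^\infty s(h)$ by $\theta(x)=\Omega^*\delta(x)\Omega$. By \eqref{eq:equiv} we have $\sigma_t(\theta(x))=h^{-it}\theta(\sigma_t(x))h^{it}$. Lemma \ref{wm} shows that $\theta(L\Gamma)$ is contained in $Q^\infty$ and commutes with $h$.

Let $\nu(I)=\Tr(1_I(h))$ be the spectral distribution of $h$ on $\R_{>0}$. We claim that $\nu*\nu=\nu$, for the multiplicative convolution. To see this, we trivialize the cocycle in \eqref{eq:coass} in two ways. Define rows over $M\ovt N\ovt N$ by
$$\Omega'=(\id\otimes\delta_N)(\Omega),\qquad\Omega''=(\delta\otimes\id)(\Omega)\,\Omega_{12}.$$
Here all maps are applied entrywise, the subscript $12$ means that we tensor with $1$ in the third leg, and $\Omega''$ is indexed by pairs. Both rows are coisometries. Put $C_t=(\id\otimes\delta_N)(c_t)$ and $h'=(\id\otimes\delta_N)(h)$. Then $C_t\sigma_t(\Omega')=\Omega'h'^{it}$. By \eqref{eq:coass} and \eqref{eq:equiv},
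\begin{align*}
C_t\sigma_t(\Omega'')&=(\delta\otimes\id)\big(c_t\sigma_t(\Omega)\big)\,\big(c_t\sigma_t(\Omega)\big)_{12}\\
&=(\delta\otimes\id)(\Omega h^{it})\,\Omega_{12}h_{12}^{it}
=\Omega''\,(\theta\otimes\id)(h^{it})\,h_{12}^{it}.
\end{align*}
The operators $(\theta\otimes\id)(h)$ and $h_{12}$ commute. Their product $h''$ is affiliated with $(Q\ovt N)^\infty$ and has support $\Omega''^*\Omega''$. Apply Lemma \ref{wm}, with $N\ovt N$ in place of $N$, to the partial isometry $\Omega''^*\Omega'$. It lies in $(Q\ovt N)^\infty$ and conjugates $h'$ to $h''$. So $h'$ and $h''$ have the same spectral distribution.

Since $\delta_N$ preserves the trace, the distribution of $h'$ is $\nu$. For a Borel set $I$ with $\nu(I)<\infty$, the functional $y\mapsto\Tr(1_I(h)\theta(y))$ is a finite normal trace on the factor $L\Gamma$. So it is $\nu(I)$ times the canonical trace. It follows that
$$\Tr\big(1_I(h)_{12}\,(\theta\otimes\id)(1_{I'}(h))\big)=\nu(I)\nu(I')$$
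for all Borel sets $I'\subset\R_{>0}$. The distribution of $h''$ is therefore $\nu*\nu$, and the claim is proved.

As $\Tr(h)=1$, the measure $d\mu(r)=r\,d\nu(r)$ is a probability measure, and $\mu*\mu=\mu$. Its Fourier transform is continuous, takes values in $\{0,1\}$ and equals $1$ at the origin. So $\mu$ is the point mass at $1$. This means that $h$ is a projection.

The center of $Q^\infty$ is $1\otimes\mathcal Z(N)$. For $z$ in this center, \eqref{eq:psi} gives
$$\Tr(hz)=\psi_\delta(\Omega z\Omega^*)=\psi_\delta(z)=\tau(z).$$
So $h$ has center valued trace $1$, and there is a column $X$ over $Q$ with $X^*X=1$ and $XX^*=h$. The unitary $\Omega X\in\cM$ satisfies $c_t\sigma_t(\Omega X)=\Omega X$, as required.
\end{proof}

\subsection*{Atomicity of the relative commutant}

Define
$$\cE=\{y\in B'\cap M_1\mid\widehat\sigma_t(y)=y\ \text{ for all }t\in\R\}.$$
This von Neumann algebra is globally invariant under $\widehat\beta_s$ for $s\in\Lambda$ and under $\Ad(u_g)$ for $g\in\Gamma$. These two actions commute.

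\begin{Pro}\label{atomic}
The algebra $\cE$ is a direct sum of matrix algebras. The group $\Lambda$ permutes the summands transitively, with amenable stabilizers.
\end{Pro}
\begin{proof}
Take $\Omega$ as in Proposition \ref{untwist} and put $\theta=\Ad(\Omega^*)\circ\kappa$. By \eqref{eq:equiv} we have $\theta\circ\widehat\sigma_t=(\sigma_t\otimes\id)\circ\theta$. Hence
$$\theta(\cE)\subset L\Gamma\ovt\B(\ell^2(\Lambda)).$$
So on $L^2(\cM)=L^2(M)\otimes\ell^2(\Lambda)$, the algebra $\theta(\cE)$ commutes with $\theta(B)$, with $JMJ\otimes1$, and with the projection $e_Q=e_{L\Gamma}\otimes1$ onto $L^2(Q)$.

Fix $x\in B\setminus\C1$ and put $y=\theta(x)\in\cM$. As $x$ is not fixed by $\sigma$, we have $y\notin Q$. Let $b\in B$ be an elementary tensor of centered elements over a nonempty finite set $S\subset\Gamma$, so that $\eta=\varphi^{1/2}b\in H_S$. The operator
$$T=e_Q\,y\,(Jb^*J\otimes1)\,e_Q\in\B(L^2(M))\ovt N$$
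commutes with $\theta(\cE)$. Let $q$ run through the unitaries $u_l\otimes\lambda_s$, for $l\in\Gamma$ and $s\in\Lambda$. They give an orthonormal basis of $L^2(Q)$. Since $u_g\eta=(U_g\eta)u_g$, we have
$$(\Tr\otimes\tau)(T^*T)=\sum_{g\in\Gamma}\big\|e_Q\big(y\,(U_g\eta)\big)\big\|^2=\sum_{g\in\Gamma}\sum_q\big|\big\langle(U_g\eta)q^*,\,y^*\varphi^{1/2}\big\rangle\big|^2 .$$
The vector $(U_g\eta)q^*$ lies in $H_{gS}\otimes\C q^*$. These subspaces are orthogonal for distinct pairs $(gS,q)$, and at most $|S|$ elements $g$ give the same set $gS$. By Bessel's inequality,
$$(\Tr\otimes\tau)(T^*T)\leq|S|\,\|\eta\|^2\,\|y\|^2<\infty .$$
The vectors $\eta q^*$, for all choices of $S$, $b$ and $q$, are total in $L^2(\cM)\ominus L^2(Q)$. Since $y\notin Q$, we can choose $b$ such that $T\neq0$.

The positive operator $a=W^*\Omega T^*T\Omega^*W$ belongs to $\B(L^2(M))\ovt N$, is nonzero, and has finite trace. By \eqref{eq:kappa}, it commutes with $\sum_s\widehat\beta_s(y')\otimes f_s$ for all $y'\in\cE$. Its $(e,e)$ matrix entry $(\id\otimes\tau)(a)$ is therefore a nonzero positive trace class operator on $L^2(M)$ which commutes with $\cE$. An eigenspace of this operator gives a nonzero finite dimensional normal representation of $\cE$. So $\cE$ has a minimal central projection $z$ such that $\cE z$ is a matrix algebra.

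The $\widehat\beta$-fixed elements of $\cE$ lie in $B'\cap M=\C1$. Hence the distinct $\Lambda$-translates of $z$ sum to $1$. This proves everything except the amenability of the stabilizer $\Lambda_0$ of $z$.

Write $B$ as the weak closure of an increasing union of finite dimensional unital subalgebras $B_n$. Averaging over $\mathcal U(B_n)$ and taking a pointwise $\sigma$-weak limit gives a unital completely positive map $M_1\to B'\cap M_1$. Averaging further over $\widehat\sigma$ with an invariant mean on $\R$, we obtain a unital completely positive map $\Phi\colon M_1\to\cE$. Both operations commute with the normal automorphisms $\widehat\beta_s$. Let $\mathrm{tr}$ be the normalized trace of $\cE z$. Then
$$\ell^\infty(\Lambda)\ni F\mapsto\mathrm{tr}\Big(z\,\Phi\Big(\sum_{s\in\Lambda}F(s)p_s\Big)\Big)$$
is a state on $\ell^\infty(\Lambda)$ which is invariant under right translation by $\Lambda_0$. So $\Lambda_0$ is amenable.
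\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thmA}]
Since the action on the factor $A$ is outer, $M'\cap M_1=J(A'\cap M)J=\C1$. So the only elements of $\cE$ fixed by $\Gamma$ are the scalars. By Proposition \ref{atomic}, both $\Gamma$ and $\Lambda$ act transitively on the set of minimal central projections of $\cE$.

Fix such a projection $z$, with stabilizers $\Gamma_0\leq\Gamma$ and $\Lambda_0\leq\Lambda$. The two actions commute and $\Gamma$ is transitive, so all minimal central projections have the same stabilizer in $\Lambda$. Thus $\Lambda_0$ is normal, and it is amenable by Proposition \ref{atomic}. The formula
$$u_gzu_g^*=\widehat\beta_s^{-1}(z)\qquad\text{for }s\in\pi(g)$$
defines a surjective homomorphism $\pi\colon\Gamma\to\Lambda/\Lambda_0$ with kernel $\Gamma_0$.

Put $D=A\rtimes\Lambda_0$, which is a factor. The algebra of $\Lambda_0$-fixed points in $M_1$ is the factor $(JDJ)'=\langle M,D\rangle$. It contains $z$ and the Jones projection $e_D=\sum_{r\in\Lambda_0}p_r$. We claim that both projections are infinite in $\langle M,D\rangle$. The corner by $z$ contains the type III factor $Bz$. The corner by $e_D$ is isomorphic to $D$. If $D$ were finite, then every $\Ad(v_s)$ would preserve its unique tracial state, and $M$ would be finite. This proves the claim.

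Since $\langle M,D\rangle$ is a $\sigma$-finite factor, it contains a partial isometry $V$ with $V^*V=z$ and $VV^*=e_D$. The families $(\widehat\beta_s(z))_s$ and $(\widehat\beta_s(e_D))_s$, indexed by $s\in\Lambda/\Lambda_0$, are both partitions of unity. Hence
$$u=\sum_{s\in\Lambda/\Lambda_0}\widehat\beta_s(V)$$
is a unitary. It is fixed by $\widehat\beta$, so $u\in M$, and $u\widehat\beta_s(z)u^*=\widehat\beta_s(e_D)$ for all $s$.

An element of $M$ which commutes with $e_D$ lies in $D$. As $B$ commutes with $z$, we get $uBu^*\subset D$. For $g\in\Gamma$ and $s\in\pi(g)$, we have
$$(uu_gu^*)\,e_D\,(uu_gu^*)^*=\widehat\beta_s^{-1}(e_D)=v_se_Dv_s^* .$$
So $uu_gu^*\in v_sD=Dv_s$. It follows that for $b\in B$, the element $E_D(ubu_gu^*)$ equals $ubu_gu^*$ if $g\in\Gamma_0$, and vanishes otherwise. We conclude that $D=E_D(M)=u(B\rtimes\Gamma_0)u^*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
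In item (1), the group $\Lambda_0$ is trivial. In item (2), suppose first that $A$ is amenable. Then $B\rtimes\Gamma_0\simeq A\rtimes\Lambda_0$ is amenable, and so is its subalgebra $L\Gamma_0$, which is with expectation. Hence $\Gamma_0$ is an amenable normal subgroup, and it is trivial. If instead $\Lambda$ is non-amenable, then $\Lambda_0\neq\Lambda$ and so $\Gamma_0\neq\Gamma$. For simple $\Gamma$ this again makes $\Gamma_0$ trivial. When both subgroups are trivial, we have $uBu^*=A$ and $uu_gu^*\in\mathcal U(A)v_{\pi(g)}$, which is a cocycle conjugacy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
By Theorem \ref{thmA} and Corollary \ref{corB}(2), we may assume that
$$M=A\rtimes\Lambda,\qquad B=A\rtimes\Lambda_0,\qquad v_s\in\mathcal U(B)u_{\varpi(s)}\quad(s\in\Lambda),$$
where $\varpi\colon\Lambda\to\Gamma$ is a surjective homomorphism with kernel $\Lambda_0$. Extend $\psi$ to $M$ by $E_A$. Then $v_s\in M_\psi$ for all $s$. Also $\psi=\psi\circ E_B$, so that $[D\psi:D\varphi]_t\in B$.

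The group $\Lambda$ is non-amenable, and its conjugation representation on the coarse $M$-bimodule is a multiple of the regular representation. We may therefore apply Proposition \ref{states} with $N=\C$, $\Sigma=\{e\}$ and $G=\{v_s\mid s\in\Lambda\}$. We get a row $\Omega$ over $B$ and a positive trace class operator $h$ on $\ell^2$. Put $H=s(h)\ell^2$ and $\omega=\Tr(h\,\cdot\,)$. Then
$$\Theta\colon(M,\psi)\to(M\ovt\B(H),\varphi\otimes\omega),\qquad\Theta(x)=\Omega^*x\Omega,$$
is a state preserving isomorphism which maps $B$ onto $B\ovt\B(H)$.

The unitary $\Theta(v_s)(u_{\varpi(s)}^*\otimes1)$ lies in $B\ovt\B(H)$ and in the centralizer of $\varphi\otimes\omega$. By Lemma \ref{wm}, it also lies in $L\Gamma\ovt\B(H)$ and commutes with $h$. Hence
$$\Theta(v_s)=u_{\varpi(s)}\otimes\rho(s)$$
for a unitary representation $\rho$ of $\Lambda$ which commutes with $h$. So $\Theta|_B$ has the required equivariance.

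The restriction of $\rho$ to $\Lambda_0$ extends to a normal representation of $L\Lambda_0$, and it preserves the finite dimensional eigenspaces of $h$. The von Neumann algebra of an infinite group has no nonzero finite dimensional normal representation. So $\Lambda_0$ is finite.

Finally, suppose that $\Lambda_0$ is trivial and $\beta$ is weakly mixing. The operators on an eigenspace of $h$ form a finite dimensional $\Ad\rho$-invariant subspace of $\B(H)$. It must consist of scalars, so $H$ is one dimensional. Then $\Theta|_A$ conjugates $\beta$ to $\alpha\circ\varpi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
The center of $M_1$ is $J\mathcal Z(A)J$. It commutes with $M$ and with $\Delta_\chi^{it}$, because $\sigma^\chi$ is trivial on $\mathcal Z(A)$. So it is contained in the center of $\cE$, which is atomic by Proposition \ref{atomic}. Hence $\mathcal Z(A)$ is atomic.

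If $A$ were abelian, then $M$ would be the crossed product of an atomic abelian algebra. The counting measure on the atoms is $\Lambda$-invariant, so $M$ would be semifinite. This is impossible, since $M$ contains the type III factor $B$ with expectation.
\end{proof}

{\small
\begin{thebibliography}{HSV16}
\bibitem[AD95]{AD95} C. Anantharaman-Delaroche, \textit{Amenable correspondences and approximation properties for von Neumann algebras}. Pacific J. Math. \textbf{171} (1995), 309--341.
\bibitem[HSV16]{HSV16} C. Houdayer, D. Shlyakhtenko and S. Vaes, \textit{Classification of a family of non almost periodic free Araki--Woods factors}. J. Eur. Math. Soc. \textbf{21} (2019), 3113--3142.
\bibitem[Io10]{Io10} A. Ioana, \textit{W$^*$-superrigidity for Bernoulli actions of property (T) groups}. J. Amer. Math. Soc. \textbf{24} (2011), 1175--1226.
\bibitem[Io12]{Io12} A. Ioana, \textit{Cartan subalgebras of amalgamated free product $\rm II_1$ factors}. Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015), 71--130.
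\bibitem[Is19]{Is19} Y. Isono, \textit{Unitary conjugacy for type $\rm III$ subfactors and W$^*$-superrigidity}. J. Eur. Math. Soc. \textbf{24} (2022), 1679--1721.
\bibitem[Ma16]{Ma16} A. Marrakchi, \textit{Solidity of type $\rm III$ Bernoulli crossed products}. Comm. Math. Phys. \textbf{350} (2017), 897--916.
\bibitem[Po05]{Po05} S. Popa, \textit{Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups}. Invent. Math. \textbf{170} (2007), 243--295.
\bibitem[Po06]{Po06} S. Popa, \textit{On the superrigidity of malleable actions with spectral gap}. J. Amer. Math. Soc. \textbf{21} (2008), 981--1000.
\bibitem[PV09]{PV09} S. Popa and S. Vaes, \textit{Group measure space decomposition of $\rm II_1$ factors and W$^*$-superrigidity}. Invent. Math. \textbf{182} (2010), 371--417.
\bibitem[PV11]{PV11} S. Popa and S. Vaes, \textit{Unique Cartan decomposition for $\rm II_1$ factors arising from arbitrary actions of free groups}. Acta Math. \textbf{212} (2014), 141--198.
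\bibitem[PV12]{PV12} S. Popa and S. Vaes, \textit{Unique Cartan decomposition for $\rm II_1$ factors arising from arbitrary actions of hyperbolic groups}. J. Reine Angew. Math. \textbf{694} (2014), 215--239.
\bibitem[Ta03]{Ta03} M. Takesaki, \textit{Theory of operator algebras $\rm II$}. Encyclopaedia Math. Sci. \textbf{125}, Springer, 2003.
\bibitem[VV14]{VV14} S. Vaes and P. Verraedt, \textit{Classification of type $\rm III$ Bernoulli crossed products}. Adv. Math. \textbf{281} (2015), 296--332.
\bibitem[Ve15]{Ve15} P. Verraedt, \textit{Bernoulli crossed products without almost periodic weights}. arXiv:1508.07417.
\end{thebibliography}
}
\end{document}
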